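\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cd}[1]{|#1|_\circ}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\tri}{tri}
\DeclareMathOperator{\round}{round}

\begin{document}
\title{Sample-optimal robust algorithms for computing a sparse DFT in sub-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The R-FFAST algorithm of Pawar and Ramchandran recovers a $k$-sparse DFT of length $n$ from $O(k\log^3n)$ samples in Gaussian noise, using $O(k\log^4n)$ operations. It needs a random support, a special length and a high signal-to-noise ratio (SNR). We give an algorithm for every length, every support and every constant SNR. It uses the optimal $O(k\log n)$ samples and $O(k\log^{1+\eps}n)$ expected operations, and it fails with polynomially small probability.

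We then drop all assumptions on the signal and the noise. When $n$ is a prime power, we obtain the standard $\ell_2/\ell_2$ guarantee with $O(k\log n)$ samples and $O(k\log^2n)$ operations. These two bounds were previously attained only by separate algorithms. The main new step is to learn, from one long run of samples, short filters that cancel the strong frequencies.
\end{abstract}

\section{Introduction}

The FFT computes an $n$-point Discrete Fourier Transform (DFT) in $O(n\log n)$ operations. If only $k$ coefficients are significant, much less should suffice, although at constant SNR about $k\log(n/k)$ samples must be read. Pawar and Ramchandran \cite{rffast} treat white Gaussian noise, with coefficients from a finite constellation on a uniformly random support. For lengths with suitable coprime factors and a sufficiently high SNR, their R-FFAST algorithm recovers the DFT exactly with probability $1-O(1/k)$. It uses $O(k\log^3n)$ samples and $O(k\log^4n)$ operations. For arbitrary signals, one can have either $O(k\log^2n)$ operations and as many samples \cite{hikp}, or $O(k\log n)$ samples and $O(k\log^{4+\eps}n)$ operations \cite{k17}.

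In this paper we reach the optimal number of samples in both settings, without paying for it in time. For exact recovery in Gaussian noise, the expected running time is within a factor $\log^\eps n$ of the time needed to read the samples. For arbitrary signals, it is $O(k\log^2n)$. Both algorithms choose all sampling positions before seeing the signal.

The results have limits. The first time bound is an expectation, and we do not reach $O(k\log n)$ operations. We do not claim that the sample bound is optimal when the SNR grows with $n$. The second result has constant success probability, and it loses a factor of at most $(\log\log n)^{1+o(1)}$ for general $n$. The constants are very large, and we report no experiments.

Section~\ref{sec:model} sets up the problem, Section~\ref{sec:main} states the results, and Section~\ref{sec:rel} reviews earlier work. Section~\ref{sec:ex} illustrates the ideas, and Section~\ref{sec:freq} treats the estimation of one frequency. Sections~\ref{sec:front} and~\ref{sec:back} describe the front-ends and the back-ends. Proofs are in the appendices.

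\section{Signal model and problem formulation}\label{sec:model}

Write $e(u)=e^{2\pi\imath u}$, and let $\cd u$ be the distance from $u$ to the nearest integer. We may sample
\[
y[t]=\sum_{f\in\Z_n}Y_f\,e(ft/n),\qquad t\in\Z_n .
\]
Put $\kappa=n/\varphi(n)$, where $\varphi$ is Euler's function. Then $\kappa\le2$ for prime powers, and $\kappa=O(\log\log n)$ always. We consider two models.

\begin{itemize}
\item \textbf{Gaussian model.} Here $y=x+z$, where the $z[t]$ are i.i.d.\ $\mathcal{CN}(0,\sigma^2)$. Thus $Y=X+Z$ with i.i.d.\ $Z_f\sim\mathcal{CN}(0,\sigma^2/n)$. The vector $X$ has $k$ non-zero entries in arbitrary positions. Its entries lie in a set $\mathcal A\ni0$ whose points are at least $\Delta$ apart, and the nearest point of $\mathcal A$ can be found in $O(\log n)$ operations. The decoder knows $k$, $\mathcal A$, $\Delta$ and a number
\[
K\ge(\|X\|^2+\sigma^2)/\Delta^2 .
\]
Note that $k\le K$. We set $\mathrm{SNR}=\|X\|^2/\sigma^2$. For a scaled copy of a fixed finite constellation one can take $K=O(k(1+1/\mathrm{SNR}))$.
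\item \textbf{General model.} The vector $Y$ is arbitrary. We write $Y_{-k}$ for $Y$ with its $k$ largest entries set to zero.
\end{itemize}

Arithmetic is exact. Unit cost is charged for arithmetic operations, comparisons, square roots, $e(\cdot)$, rounding to an $O(\log n)$-bit integer, memory access and random draws. The sampling pattern is drawn off-line. Throughout, $n$ is sufficiently large.

We use two facts repeatedly. For uniform $a\in\Z_n$, we have $\E|\sum_fV_fe(af/n)|^2=\|V\|^2$. If $W$ independent events each have probability at most $p$, then at least half of them occur with probability at most $(4p)^{W/2}$.

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:1}
Fix $\delta,\eps\in(0,1)$ and $C\ge1$. In the Gaussian model with $K\le n^\delta$, there is a non-adaptive algorithm with the following properties, for every $X$.
\begin{itemize}
\item \textbf{Sample complexity:} it reads $O(K\log n)$ samples.
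\item \textbf{Computational complexity:} it performs $O(K\log^{1+\eps}n)$ operations in expectation.
\item \textbf{Probability of success:} it outputs $X$ with probability at least $1-n^{-C}$.
\end{itemize}
\end{theorem}
\begin{proof}See Appendix~\ref{app:1}.\end{proof}

\begin{prop}\label{prop:low}
Suppose a non-adaptive algorithm recovers, with probability at least $1/2$, every $X$ whose $k$ non-zero entries all equal a given number. Then it reads at least $(\frac12\log_2\binom nk-1)/\log_2(1+\mathrm{SNR})$ samples.
\end{prop}
\begin{proof}See Appendix~\ref{app:low}.\end{proof}

So for a fixed constellation, the sample bound of Theorem~\ref{thm:1} is optimal whenever $\mathrm{SNR}=O(1)$, including when the SNR tends to zero.

\begin{remark}
The model of \cite{rffast} is stated with $\sigma=1$, while its analysis puts unit-variance noise in each bin, which corresponds to $\sigma^2=\Theta(k)$. In both readings $K=O(k)$. For any prior on $X$, Markov's inequality gives one fixed sampling pattern that meets the bounds of Theorem~\ref{thm:1} up to a factor $3$. For a worst-case time bound, run $O(\log n)$ independent copies and stop each after a constant multiple of the expected time. This uses $O(K\log^2n)$ samples and $O(K\log^{2+\eps}n)$ operations, and it still fails with polynomially small probability.
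\end{remark}

\begin{theorem}\label{thm:2}
Fix $C\ge1$. Let $0<\eps\le1$ and $\nu=\kappa/\eps$. In the general model there is a non-adaptive algorithm that outputs a $6k$-sparse vector $\chi$, with the following properties.
\begin{itemize}
\item \textbf{Sample complexity:} it reads $O(\nu\log(2\nu)\,k\log n)$ samples.
\item \textbf{Computational complexity:} it performs $O(\nu k\log^2n)$ operations.
\item \textbf{Probability of success:} with probability at least $9/10$,
\[
\|Y-\chi\|^2\le(1+\eps)\|Y_{-k}\|^2+n^{-C}\|Y\|^2 .
\]
\end{itemize}
No estimate of $\|Y\|$ or $\|Y_{-k}\|$ is needed.
\end{theorem}
\begin{proof}See Appendix~\ref{app:2}.\end{proof}

For prime powers $n$ and fixed $\eps$, the bounds are $O(k\log n)$ and $O(k\log^2n)$. For $k\le n^\delta$, the first matches the $\Omega(k\log(n/k))$ lower bound for non-adaptive $\ell_2/\ell_2$ recovery \cite{pw}.

\section{Related work}\label{sec:rel}

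R-FFAST extends the noiseless FFAST algorithm \cite{ffast}. An earlier robust version uses $O(k\log n)$ samples but does not run in sub-linear time \cite{isit}. According to \cite{rffast}, a randomized variant \cite{lpr} uses $O(k\log^{4/3}n)$ samples and $O(k\log^{7/3}n)$ operations. For random supports, $O(k\log n)$ samples and $O(k\log^2n)$ operations are known for the two-dimensional DFT with $k=\Theta(\sqrt n)$ \cite{ghazi} and for the Walsh--Hadamard transform \cite{spright}.

For arbitrary signals, with $n$ a power of two, Hassanieh, Indyk, Katabi and Price \cite{hikp} use $O(k\log n\log(n/k))$ samples and operations. Their guarantee has the same additive term as ours. Indyk, Kapralov and Price \cite{ikp} come within powers of $\log\log n$ of both bounds of Theorem~\ref{thm:2}. Indyk and Kapralov \cite{ik} use $O(k\log n)$ samples and $O(n\log^3n)$ operations. They obtain the stronger $\ell_\infty/\ell_2$ guarantee, which we do not. Kapralov \cite{k17} uses $O(k\log n)$ samples and $O(k\log^{4+\eps}n)$ operations, given an estimate of the tail. His sample bound is better than ours by a logarithm of the accuracy. Recent work still lists the best sample and time bounds as separate results \cite{ccsw}. Cheraghchi and Lyu \cite{cl} treat all dimensions, with $O(k\log n\log k)$ samples and time polynomial in $k\log n$.

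We borrow several ideas. Random dilation of the spectrum comes from \cite{gms}. Estimating a filter output by random sampling goes back at least to \cite{km}. Location by blocks of bits, subtraction inside bins and the outer loop of Theorem~\ref{thm:2} follow \cite{glps,hikp}. Our use of the block search is also related to noisy binary splitting in group testing \cite{pst}. Our learned filter is Capon's minimum-variance beamformer \cite{capon} with diagonal loading, and we analyse it with an inequality of Montgomery and Vaughan \cite{mv}. Word packing with table lookups is a standard device; see \cite{alman} for its use in transforms.

\section{The two algorithms exemplified}\label{sec:ex}

\emph{One weak tone left in Gaussian noise.} Suppose all tones but one have been peeled. Finding the last one still takes $\Omega(K\log n)$ samples at constant SNR, so the stages of peeling cannot each have fresh location samples. Our stages share them. Each stage adds only a short detector, which says where to start looking. To make the detector a fresh hash, we stretch time by a random \emph{real} factor and round each sampling time at random. The rounding acts like extra white noise.

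\emph{A weak tone beside a strong one.} Suppose two tones differ in size by a factor $n^{10}$. To suppress the strong tone, the fixed windows of \cite{hikp} are $\log n$ times longer than the number of bins. Location needs $\log n$ windows, which gives $k\log^2n$ samples. A filter with a zero at the strong tone needs no extra length. We show that for most tones such a short filter exists, even when it must cancel many others. We then learn a good enough filter from one run of $O(k\log n)$ samples, and apply it to $O(\log n)$ runs of length $O(k)$.

\section{Frequency estimation from unreliable tests}\label{sec:freq}

\begin{lemma}\label{lem:col}
Let $0<u\le1$.
\begin{enumerate}
\item[(a)] If $g$ is a uniform unit of $\Z_n$ and $f\not\equiv0$, then $\Pr(\cd{gf/n}\le u)\le2\kappa u$.
\item[(b)] If $s$ is uniform on $[S,2S]$ and $|\zeta|>u/S$, then $\Pr(\cd{s\zeta}\le u)\le6u$.
\item[(c)] If $t$ is uniform on $\{1,\dots,M\}$ and $1/M\le|\zeta|\le u$, then $\Pr(\cd{t\zeta}\le u)\le9u$.
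\end{enumerate}
\end{lemma}

Both algorithms locate a real number $\eta^*$ using tests $\mathcal T_1,\mathcal T_2,\dots$, each of which accepts or rejects any real $\eta$. Fix $r_0>0$, $c\in(0,1]$ and integers $J,W\ge1$. Put $r_i=2^{-i}r_0$.

The procedure \textsc{Search} starts from a point $\eta_0$. For $j=0,\dots,\lceil J/W\rceil-1$, it examines the multiples of $cr_{(j+2)W}$ within $2r_{jW}$ of $\eta_j$. It takes as $\eta_{j+1}$ any of them that is accepted by more than half of the tests $\mathcal T_i$ with $(j+1)W<i\le(j+2)W$, and it gives up if there is none. It evaluates $O(c^{-1}(J+W)4^W)$ tests in all. We always take $J=\lceil\log_2n\rceil+2$.

\begin{lemma}\label{lem:search}
Suppose the tests are independent. Suppose $\mathcal T_i$ rejects $\eta$ with probability at most $p$ when $|\eta-\eta^*|\le cr_i$, and accepts $\eta$ with probability at most $p$ when $r_i\le|\eta-\eta^*|\le3r_0$. Then, outside an event of probability $O(c^{-1}J4^W(4p)^{W/2})$, \textsc{Search} returns a point within $r_J$ of $\eta^*$ from every start within $r_0$ of $\eta^*$.
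\end{lemma}
\begin{proof}See Appendix~\ref{app:search} for both lemmas.\end{proof}

\section{Front-end architectures}\label{sec:front}

\subsection{Randomly rounded snapshots for the Gaussian model}

Let $\sinc u=\sin(\pi u)/(\pi u)$ and $\tri u=\max(0,1-|u|)$. Let $\beta>0$ be a small constant depending on $\eps$. Take $B=O(K)$ to be a power of two with $K/B\le\beta$ and $1/\log_2B\le\beta$.

A \emph{snapshot} has as parameters a unit $g\in\Z_n$ and a real $s\ge1$. Draw $a\in\Z_n$ uniformly. Independently for $j=1,\dots,B$, draw an integer $t_j=t$ with probability $B^{-1}\sinc^2(t/B)$, and then an integer $\tau_j=\tau$ with probability $\sinc^2(st_j-\tau)$. The bins are
\[
U_b=\frac1B\sum_{j=1}^By[a+g\tau_j]\,e(-bt_j/B),\qquad b\in\Z_B .
\]
They form one DFT of length $B$, which we need only at low precision.

\begin{lemma}\label{lem:fft}
Let $B$ be a large power of two. Given $v\in\mathbb C^B$, one can compute a random vector whose mean is the unitary DFT of $v$ and whose entries have variance at most $1/\log_2B$. This takes $O(B\log\log B+\|v\|^2)$ operations in expectation, and $O(B\log B)$ always.
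\end{lemma}
\begin{proof}See Appendix~\ref{app:fft}.\end{proof}

Let $\tilde U$ be the result of applying this lemma in units of $\Delta$. The \emph{images} of a frequency $f$ are the one or two numbers $\eta\in(-1,1)$ congruent to $gf/n$ modulo $1$. The \emph{main image} is one with $|\eta|\le1/2$. The gain of $f$ in bin $b$ is
\[
G_b(f)=\sum_{\text{images }\eta}\tri(\eta)\,\tri(B\cd{s\eta-b/B}),
\]
so that $\sum_bG_b(f)=1$. Put $b(\eta)=\round(Bs\eta)\bmod B$. The definition gives two facts.
\begin{itemize}
\item[(G1)] If $\eta$ is within $1/(4sB)$ of the main image of $f$, then $G_{b(\eta)}(f)\ge1/8$.
\item[(G2)] If $G_{b(\eta)}(f)\ne0$, then $\cd{s(\eta-\eta')}\le3/(2B)$ for an image $\eta'$ of $f$.
\end{itemize}

\begin{lemma}\label{lem:snap}
For fixed $Y,g,s,b$ and any vector $V$,
\[
\E\Big|\tilde U_b-\sum_fV_fG_b(f)e(af/n)\Big|^2\le\frac{\|Y\|^2}B+\beta\Delta^2+\sum_f|Y_f-V_f|^2G_b(f)^2 .
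\]
Moreover, $\E\|U\|^2\le2\|Y\|^2$.
\end{lemma}
\begin{proof}See Appendix~\ref{app:fft}.\end{proof}

Let $\ell_0=\lceil\frac\eps3\log_2\log_2n\rceil$. The \emph{depths} are the numbers $\ell_j=2^j\ell_0$ not exceeding $\frac{1-\delta}2\log_2n$. The front-end has a large constant number $T$ of independent \emph{chains}, and a \emph{verifier}. All stretch factors below are uniform and independent.
\begin{itemize}
\item A chain has its own uniform unit $g$. For each level $i\le4\log_2n$, it has one snapshot with $s\in[2^i,2^{i+1}]$. The test of that level accepts $\eta$ if $|\tilde U_{b(\eta)}|\ge\Delta/20$.
\item For each depth $\ell$, the chain also has a \emph{detector}. This consists of $\ell$ independent snapshots sharing one $s\in[2^\ell,2^{\ell+1}]$.
\item The verifier has $O(\log n)$ snapshots with $g=1$, each with its own $s\in[n,2n]$.
\end{itemize}
There are $O(\log n)$ snapshots, and so $O(K\log n)$ samples.

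\subsection{A filter bank for the general model}

Let $F=\lceil C_1\log n\rceil$ for a large constant $C_1$, and let $\gamma=e^{-F/8}$. For a power of two $D\ge2$, put
\[
\Phi(\theta)=\Big(\frac{\sin4\pi D\theta}{4D\sin\pi\theta}\Big)^2,\qquad H(\theta)=\Pr\big(\mathrm{Bin}(F,\Phi(\theta))>F/2\big).
\]
Then $H(\theta)=\sum_{|t|<4DF}h_te(\theta t)$ takes values in $[0,1]$, and it can be evaluated in $O(F)$ operations. We have $\Phi\ge3/4$ for $\cd\theta\le1/(15D)$, and $\Phi\le1/4$ for $\cd\theta\ge1/(4D)$. By Hoeffding's inequality, $H\ge1-\gamma$ on the first set and $H\le\gamma$ on the second.

Fix a unit $g$, and put $\theta_f=gf/n\bmod1$. The \emph{$D$-bank} has one band for each multiple $c$ of $1/(8D)$, namely the open arc of radius $1/(4D)$ about $c$. A point lies in at most four bands. The output of band $c$ at offset $a$ is
\[
\sum_th_te(-ct)\,y[a+gt]=\sum_fY_fH(\theta_f-c)e(af/n).
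\]
Folding $t$ modulo $8D$ and one FFT give all these outputs in $O(DF)$ operations. For $D=1$ we instead use a single band, the whole circle, with $H\equiv1$.

Given a current estimate $\chi$, put $R=Y-\chi$. From each band we subtract the contribution of the entries of $\chi$ that lie in it. Once the values of $H$ are known, this costs $O(\|\chi\|_0)$ per offset. We obtain the \emph{band signal}
\begin{equation}\label{eq:band}
v(a)=\sum_fV_fe(af/n).
\end{equation}
Here $V_f=H(\theta_f-c)R_f$ inside the band. The $V_f$ outside the band have total energy at most $\gamma^2\|Y\|^2$.

Put $\psi_f=D\theta_f\bmod1$. Within a band, this map multiplies circular distances by $D$. A polynomial $w(\psi)=\sum_{j\ge0}w_je(j\psi)$ acts as a filter:
\[
(w*v)(a)=\sum_jw_j\,v(a+gDj)=\sum_fw(\psi_f)V_fe(af/n).
\]
We write $\|w\|^2=\sum_j|w_j|^2$ and $\|w\|_\infty=\max_\psi|w(\psi)|$. The next lemma is deterministic.

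\begin{lemma}\label{lem:null}
Consider $m$ points of $\mathbb R/\Z$, an integer $d\ge1$, and $0<h\le1$. Call a point isolated if all the others are farther than $h$ from it. For all but at most $4m/(dh)$ of the isolated points, there is a polynomial $Q$ of degree less than $d$ that equals $1$ at that point, vanishes at all the others, and has $\|Q\|_\infty\le8e^{12dh}$.
\end{lemma}
\begin{proof}See Appendix~\ref{app:null}.\end{proof}

\section{Back-end peeling algorithms}\label{sec:back}

\subsection{The Gaussian model}

To \emph{verify} a frequency $f$ with main image $\eta^*$, compute $\tilde U_be(-af/n)/G_b(f)$ with $b=b(\eta^*)$ in each snapshot of the verifier. Take the medians of the real and imaginary parts, and round the result to $\mathcal A$. If it is non-zero, record $f$ as found, with that value.

The decoder runs one phase for each depth $\ell=\ell_j$, and stops once $k$ frequencies are found. Let $k_j$ be $k$ minus the number found before phase $j$, and let $r_0=2^{1-\ell}/B$. In phase $j$, do the following for each chain.
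\begin{enumerate}
\item If $j=0$ or $k_j>2^{-4\ell}K$, the \emph{starts} are all multiples of $r_0$ in $[-1,1]$.
\item Otherwise, subtract $\chi_fG_b(f)e(af/n)$ from the bins of the depth-$\ell$ detector, for each $f$ found in an earlier phase with value $\chi_f$. Mark bin $b$ if more than half of its $\ell$ values now have modulus at least $\Delta/20$. The starts are the $\eta\in[-1,1]$ with $s\eta\equiv b/B\pmod1$ for a marked $b$.
\item From each start, run \textsc{Search} with $c=1/16$ and $W=\ell$, where $\mathcal T_i$ is the test of level $\ell+i$. If it returns $\eta$, verify $g^{-1}\round(n\eta)\bmod n$.
\end{enumerate}

\subsection{Locating frequencies in the general model}

Let $\alpha>0$ be a small absolute constant. Put
\[
\Gamma=8e^{19200},\qquad\Gamma_1=\Gamma\sqrt{32/\alpha},\qquad\Gamma_2=\lceil2\pi\Gamma_1/\alpha\rceil,
\]
and let $d_0\ge1600/\alpha$ be a constant. The procedure \textsc{Locate} takes $\chi$ and powers of two $D,d$ with $d_0\le d\le2F$. Put $N=Dd$ and $M=d^2$.

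Draw a uniform unit $g$ and uniform $a_0,a_1\in\Z_n$. For each test $i$, draw a uniform $a_i'\in\Z_n$ and a uniform $t_i\in\{1,\dots,2^iN\}$. For each multiple $\xi\in[0,1)$ of $1/(\Gamma_2N)$, let $v$ be the signal of the nearest band of the $D$-bank, and do the following.
\begin{enumerate}
\item Let the \emph{pilot} $\varpi$ be the value at $a_1$ of the signal of the nearest band of the $N$-bank. Skip $\xi$ if $\varpi=0$. Put $\lambda=\alpha d|\varpi|^2/(4\Gamma^2)$.
\item Among polynomials $w$ of degree less than $2d$ with $w(D\xi)=1$, find the one minimizing
\[
\mathcal E(w)+\lambda\|w\|^2,\qquad\mathcal E(w)=\frac1M\sum_{0\le j<M}|(w*v)(a_0+gDj)|^2 .
\]
\item Put $P=wL$, where $L(\psi)=d^{-1}\sum_{0\le j<d}e(j(\psi-D\xi))$. Let $\mathcal T_i$ accept $\eta$ if the following ratio is defined and
\[
\Big|\frac{(P*v)(a_i'+gt_i)}{(P*v)(a_i')}-e(t_i\eta)\Big|\le4\alpha^{1/4}.
\]
\item Run \textsc{Search} from $\xi$ with $r_0=1/N$, $c=\alpha^{1/4}/(2\pi)$ and $W=\lceil\frac12\log_2\log_2n\rceil$. If it returns $\eta$, add $g^{-1}\round(n\eta)\bmod n$ to the output list.
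\end{enumerate}

\begin{prop}\label{prop:loc}
Let $R=Y-\chi$, and let $S$ be a set of at most $k'$ frequencies, where $k'\ge1$. Let $\Lambda>0$ be at least $\|R_{\bar S}\|^2$ and at least $N\gamma^2\|Y\|^2$. For $0<\eps'\le1$, put
\[
\mu^2=\eps'\Lambda/k',\qquad\omega=\kappa k'/(\eps'N).
\]
With probability $1-O(\omega+\log^{-2}n)$, the list contains all but at most $k'/50$ of the $f\in S$ with $|R_f|\ge\mu$.

The list has size $O(N)$. The procedure reads $O(NF+DF\log n)$ samples, and only $O(NF)$ if $D=1$. It performs $O(N\log^2n+\|\chi\|_0\,d\log n)$ operations.
\end{prop}
\begin{proof}See Appendix~\ref{app:loc}.\end{proof}

\subsection{Peeling in the general model}

Start from $\chi=0$. For $r=0,1,\dots$, put $k_r=25^{-r}k$ and $\eps_r=2^{-r}\eps/60$. Let $N_r$ be the least power of two that is at least $C_22^r\kappa k_r/\eps_r$, for a large constant $C_2\ge d_0$. Let $d_r$ be the smaller of $N_r$ and the least power of two that is at least $\max(d_0,2^{-r}F)$. While $k_r\ge1$, run the following round.
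\begin{enumerate}
\item Run \textsc{Locate} with $d=d_r$ and $D=N_r/d_r$.
\item For each of $J'=O(\log2\nu)$ fresh uniform pairs $(g,a)$, compute the $N_r$-bank. For each listed $f$, form $v(a)e(-af/n)/H(\theta_f-c)$ in the band $c$ nearest to $\theta_f$. Let $\hat R_f$ be the median of these $J'$ numbers, taken separately in the real and imaginary parts.
\item Add the $\lceil4k_r\rceil$ largest estimates $\hat R_f$ to $\chi$, or all of them if there are fewer.
\end{enumerate}

\appendices

\section{Proofs of Lemmas~\ref{lem:col} and~\ref{lem:search}}\label{app:search}

\emph{Lemma~\ref{lem:col}.} In (a), $gf/n$ is uniform on the $\varphi(q)$ reduced fractions with denominator $q=n/\gcd(f,n)\ge2$. At most $2uq$ of them are within $u$ of an integer, and $q/\varphi(q)\le\kappa$.

In (b), $s|\zeta|$ is uniform on $[v,2v]$ with $v>u$. Only the integers from $1$ to $3v$ can be within $u$ of it, and each is so with probability at most $2u/v$.

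In (c), at most $M|\zeta|+2\le3M|\zeta|$ integers can be within $u$ of $t\zeta$. Each accounts for at most $2u/|\zeta|+1\le3u/|\zeta|$ values of $t$.

\emph{Lemma~\ref{lem:search}.} In step $j$, consider the $O(4^W/c)$ grid points within $3r_{jW}$ of $\eta^*$. This set does not depend on the start. The grid point nearest to $\eta^*$ loses its vote with probability at most $(4p)^{W/2}$. A point at distance at least $r_{(j+1)W}$ from $\eta^*$ wins its vote with probability at most $(4p)^{W/2}$. Exclude all these events by a union bound. Then $|\eta_j-\eta^*|\le r_{jW}$ implies $|\eta_{j+1}-\eta^*|\le r_{(j+1)W}$. \hfill$\blacksquare$

\section{Proofs of Lemmas~\ref{lem:fft} and~\ref{lem:snap}}\label{app:fft}

\emph{Lemma~\ref{lem:fft}.} Let $L=\log_2B$ and $q=\lceil3\log_2L\rceil$. Let $r$ be the largest power of two not exceeding $L/(100q)$. To \emph{round} a number means to move its real and imaginary parts to adjacent multiples of $2^{-q}$, at random and without bias. We first round the input.

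The first $L-\log_2r$ stages of the radix-two FFT transform $r$ interleaved subsequences by identical butterflies. We perform the remaining stages exactly, at cost $O(B\log r)$. In the first stages, group the $r$ entries that occupy the same position into a \emph{packet}. Call a packet small if its entries have modulus at most $L$. A small packet is stored as one integer. A butterfly maps two packets $(u,u')$ to $(\omega_0u+\omega_1u',\,\omega_0u-\omega_1u')$, where $|\omega_0|=|\omega_1|=2^{-1/2}$.

If both packets are small, we round $\omega_0$ and $\omega_1$, evaluate the butterfly, and round the results. The last rounding needs $4rq$ random bits. So the outputs, and whether they are small, are determined by at most $L/2$ bits. We read them in $O(1)$ operations from tables built in $o(B)$ operations. If a packet is not small, we unpack, evaluate exactly, round and repack, at cost $O(r)$.

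Each stage thus applies its unitary map and adds an error vector. Given the past, this error has mean zero and entries of size $O(L2^{-q})$, and it is independent between butterflies. It affects an output entry through an inner product with a fixed unit vector. Apply Cauchy--Schwarz within each butterfly, which has $2r$ entries. The variance added by the stage is then $O(rL^24^{-q})=O(L^{-3})$. The total variance is $O(L^{-2})\le1/L$. The same bound holds at intermediate stages.

Hence the expected energy after any stage is at most $\|v\|^2+B$. So a stage has at most $(\|v\|^2+B)/L^2$ large packets in expectation. These cost $O(\|v\|^2+B)$ over all stages. The table lookups cost $O(LB/r)=O(B\log\log B)$.

\emph{Lemma~\ref{lem:snap}.} The Fourier transform of $\sinc^2$ is $\tri$. Poisson summation gives
\[
\sum_\tau\sinc^2(u-\tau)e(\theta\tau)=\sum_{\eta\equiv\theta}\tri(\eta)e(\eta u),\qquad\sum_tB^{-1}\sinc^2(t/B)e(\theta t)=\tri(B\cd\theta).
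\]
Taking $\theta=0$ shows that the sampling weights are probabilities. Applying the two identities in turn gives
\[
\E[\tilde U_b\mid a]=\E[U_b\mid a]=\sum_fY_fG_b(f)e(af/n).
\]
Given $a$, the $B$ terms of $U_b$ are independent. Their mean square, averaged over $a$, is $\|Y\|^2$. So the conditional variance of $U_b$ averages to at most $\|Y\|^2/B$. Lemma~\ref{lem:fft} adds at most $\beta\Delta^2$. Averaging the squared conditional bias over $a$ gives the last term of the bound. Finally, $\E\|U\|^2\le\|Y\|^2+\sum_{b,f}|Y_f|^2G_b(f)^2\le2\|Y\|^2$. \hfill$\blacksquare$

\section{Proof of Theorem~\ref{thm:1}}\label{app:1}

\subsection{Reliability analysis}

\paragraph{The noise}
Let $q=\lceil\log^2n\rceil$. Call a chain \emph{flat} if every $q$ frequencies with consecutive values of $gf\bmod n$ satisfy $\sum|Z_f|^2\le2q\sigma^2/n$. Call $Z$ \emph{typical} if
\[
\|Z\|^2\le2\sigma^2,\qquad\max_f|Z_f|\le\Delta/10,
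\]
and, given $Z$, all chains are flat with probability at least $1-n^{-C-4}$. We have $\sigma^2/n\le n^{\delta-1}\Delta^2$. So chi-square tail bounds and Markov's inequality show that $Z$ is typical with probability $1-n^{-\omega(1)}$.

Fix a typical $Z$. Then $\|Y\|^2\le4K\Delta^2\le4\beta B\Delta^2$, and $|Y_f|\ge0.9\Delta$ on the support of $X$. Below, $p=O(\beta)$ denotes a bound on error probabilities that comes from Lemma~\ref{lem:snap} and Chebyshev's inequality. We make $p$ as small as needed by the choice of $\beta$.

\paragraph{The verifier}
Images of distinct frequencies are at least $1/n$ apart. By (G2) and Lemma~\ref{lem:col}(b), another frequency has non-zero gain in the bin used for $f$ with probability at most $18/B$. By (G1) and Lemma~\ref{lem:snap}, each estimate of $Y_f$ has mean square error $O(\beta)\Delta^2$. So it is within $\Delta/10$ of $Y_f$ with probability at least $1-p$. With $O(\log n)$ snapshots, verification returns $X_f$ for all $f\in\Z_n$, except with probability $n^{-C-4}$.

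Let $\mathcal G$ be the event that this happens and that all chains are flat. On $\mathcal G$, only true coefficients are ever recorded.

\paragraph{A chain}
Fix $f$ in the support, a depth $\ell$ and a chain. Let $\eta^*$ be the main image of $f$. Call $f$ \emph{isolated} if the frequencies $l\ne f$ with $\cd{g(l-f)/n}\le4r_0$ have $\sum|Y_l|^2\le\beta\Delta^2$. By Lemma~\ref{lem:col}(a) and Markov's inequality, this fails with probability at most $64\kappa2^{-\ell}$.

Fix a $g$ for which $f$ is isolated. Consider the test of level $\ell+i$ at a point $\eta$ within $3r_0$ of $\eta^*$. Suppose all images of a frequency are at least $r_i$ from $\eta$. By (G2) and Lemma~\ref{lem:col}(b), that frequency has non-zero gain in $b(\eta)$ with probability at most $18/B$. This applies to every $l\neq f$ outside the sum above. It also applies to $f$ if $|\eta-\eta^*|\ge r_i$.

So in that case $\E|\tilde U_{b(\eta)}|^2=O(\beta)\Delta^2$, and the test accepts with probability at most $p$. If instead $|\eta-\eta^*|\le r_i/16$, then by (G1) the frequency $f$ contributes at least $0.9\Delta/8$. The rest has mean square $O(\beta)\Delta^2$, so the test rejects with probability at most $p$. Thus Lemma~\ref{lem:search} applies.

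Call the chain \emph{good for $f$} if $f$ is isolated and the conclusion of that lemma holds. Since $r_J<1/(2n)$, a good chain yields $f$ from any start within $r_0$ of $\eta^*$. We have $\log_2n\le2^{3\ell/\eps}$ and $\kappa=O(\ell)$. So, for small $p$, the chain fails to be good with probability at most
\[
64\kappa2^{-\ell}+O\big(4^\ell(4p)^{\ell/2}\log n\big)\le2^{-\ell/2}.
\]
The chains are independent given $Z$. Hence fewer than $T/2$ of them are good for $f$ with probability at most $2^T2^{-\ell T/4}$.

\paragraph{A detector}
Now condition on everything except the detectors of phase $j$ and of later phases. This determines $\mathcal G$, the good chains, and the frequencies found earlier. Assume that $\mathcal G$ holds and that phase $j$ uses its detectors, so that $k_j\le2^{-4\ell}K$.

The images with non-zero gain in a given bin lie in at most $4s$ intervals of length $2/(sB)$. Since $sB=O(n^{(1+\delta)/2})$, each interval is covered by blocks of $q$ consecutive multiples of $1/n$ with at most $4n/(sB)$ points in total. Flatness then gives, for every $s$ and $b$,
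\[
\sum_l|Z_l|^2G_b(l)^2\le32\sigma^2/B\le32\beta\Delta^2 .
\]
Fix $s$ and apply Lemma~\ref{lem:snap} to the $\ell$ independent snapshots. A bin containing no unfound support frequency is marked with probability at most $(4p)^{\ell/2}\le2^{-4\ell}$. If $f$ is the only unfound support frequency in $b(\eta^*)$, then that bin is left unmarked with probability at most $2^{-4\ell}$. Each frequency lies in at most four bins, so
\begin{equation}\label{eq:marked}
\E[\text{number of marked bins}]\le4k_j+2^{-4\ell}B=O(2^{-4\ell}B).
\end{equation}

Suppose that $f$ is unfound and the chain is good for $f$. By isolation, all images of other support frequencies are farther than $4r_0$ from $\eta^*$. The factor $s$ is fresh. So by Lemma~\ref{lem:col}(b), some other unfound frequency lies in $b(\eta^*)$ with probability at most $18k_j/B\le18\beta2^{-4\ell}$. Hence $b(\eta^*)$ is marked with probability at least $1-2^{-\ell}$. It then supplies a start within $1/(2sB)\le r_0$ of $\eta^*$. These events are independent across chains.

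\paragraph{Conclusion}
If phase $j$ does not use its detectors, one good chain is enough to find $f$. So in either case,
\begin{equation}\label{eq:left}
\E[k_{j+1}\mathbf 1_{\mathcal G}]\le k\big(2^T2^{-\ell_jT/4}+2^{-\ell_jT/2}\big)\le2^{T+1}K2^{-\ell_jT/4}.
\end{equation}
The last depth exceeds $\frac{1-\delta}4\log_2n$. For large $T$, the right side is then at most $n^{-C-1}$. This proves the bound on the failure probability.

\subsection{Sample and computational complexity}

The samples were counted in Section~\ref{sec:front}. By Lemmas~\ref{lem:fft} and~\ref{lem:snap}, all snapshots are computed in $O(K\log n\log\log n)$ expected operations. Subtracting and marking cost $O(B\ell)$ per phase, and so $O(K\log n)$ in all.

A start at depth $\ell$ costs $O(4^\ell\log n)$, including verification. Phase $0$ therefore costs $O(8^{\ell_0}B\log n)=O(K\log^{1+\eps}n)$.

Let $j\ge1$ and $T\ge64$. By \eqref{eq:left} and Markov's inequality, the probability that $\mathcal G$ holds and $k_j>2^{-4\ell_j}K$ is $O(2^{-4\ell_j})$. In that case there are $O(2^{\ell_j}B)$ starts. Otherwise, each marked bin gives $O(2^{\ell_j})$ starts. By \eqref{eq:marked}, phase $j$ has $O(2^{-3\ell_j}B)$ starts in expectation on $\mathcal G$. They cost $O(2^{-\ell_j}B\log n)$, which sums to $O(K\log n)$.

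The decoder never uses more than $n^3$ operations. So an atypical $Z$, or the failure of $\mathcal G$, adds $O(1)$ to the expectation. The time bound also holds conditionally on each typical $Z$, which justifies the use of independent copies in Section~\ref{sec:main}. \hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:null}}\label{app:null}

Let $u_\psi=d^{-1/2}(e(j\psi))_{0\le j<d}$. Let $\Pi$ be the orthogonal projection onto the span of the $u_\psi$ at the $m$ given points. Then
\[
\int_0^1\|\Pi u_\psi\|^2\,d\psi=\operatorname{rank}(\Pi)/d\le m/d .
\]
So the set $\Omega$ on which $\|\Pi u_\psi\|^2>1/2$ has measure at most $2m/d$. The arcs of radius $h/4$ about the isolated points are disjoint. Hence at most $4m/(dh)$ of these arcs are contained in $\Omega$.

Let $\psi_0$ be any other isolated point, and pick $\psi_1\notin\Omega$ within $h/4$ of it. Define a polynomial $P$ of degree less than $d$ by
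\[
P(e(\psi))=\big((I-\Pi)u_{\psi_1}\big)^*u_\psi .
\]
It vanishes at all $m$ points, and $|P|\le1$ on the unit circle. At $z_1=e(\psi_1)$ we have $P(z_1)\ge1/2$.

Let $z_0=e(\psi_0)$ and $\rho=4h$, and let $\mathbb D$ be the open disc of radius $\rho$ about $z_0$. The other given points lie outside $\mathbb D$, and $|z_1-z_0|\le\rho/2$. Since $|P(z)|\le\max(1,|z|)^d$, we have $|P|\le A:=e^{4dh}$ on the closure of $\mathbb D$.

We now move the zeros of $P$ out of $\mathbb D$. For each zero $z_0+a\in\mathbb D$, counted with multiplicity, replace the factor $z-z_0-a$ by $(\rho^2-\bar a(z-z_0))/\rho$. Call the result $\tilde P$. The identity
\[
|\rho^2-\bar a\zeta|^2-\rho^2|\zeta-a|^2=(\rho^2-|a|^2)(\rho^2-|\zeta|^2)
\]
shows that $|\tilde P|\ge|P|$ in $\mathbb D$, with equality on its boundary, and that $|\tilde P|\le|P|$ outside. So $\tilde P$ still vanishes at the other points, and $|\tilde P(z_1)|\ge1/2$. By the maximum principle, $|\tilde P|\le A$ in $\mathbb D$, and hence on the whole unit circle.

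The polynomial $\tilde P$ has degree less than $d$ and no zeros in $\mathbb D$. So $\log(A/|\tilde P|)$ is non-negative and harmonic there. By Harnack's inequality, its value at $z_0$ is at most three times its value at $z_1$. Thus $A/|\tilde P(z_0)|\le(2A)^3$, and $Q=\tilde P/\tilde P(z_0)$ has the required properties. \hfill$\blacksquare$

\section{Proof of Proposition~\ref{prop:loc}}\label{app:loc}

Fix $f\in S$ with $|R_f|\ge\mu$, and let $\xi$ be the grid point nearest to $\theta_f$. In each of the two banks, $\theta_f$ is close enough to the centre of the band used for $\xi$ that its gain is at least $1-\gamma$.

Let $S'$ consist of the elements of $S$ in the band of the $D$-bank. Split the band signal \eqref{eq:band} as $v=v'+v''$, where $v'$ contains the terms in $S'$. Put
\[
\mathcal N=\sum_{l\notin S'}|L(\psi_l)V_l|^2,\qquad\mathcal N'=\frac1M\sum_{0\le j<M+d}|(L*v'')(a_0+gDj)|^2 .
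\]

\subsection{Conditions that hold for most frequencies}

Consider the following conditions.
\begin{enumerate}
\item[(a)] No other $l\in S$ has $\cd{\theta_l-\theta_f}\le1600/N$.
\item[(b)] The $\psi_l$ with $l\in S'$ are pairwise at least $1/(\alpha M)$ apart.
\item[(c)] $\mathcal N$ and $\mathcal N'$ are at most $(\alpha/\Gamma_1)^2|V_f|^2$.
\item[(d)] $\frac12|V_f|^2\le|\varpi|^2\le2|V_f|^2$.
\item[(e)] Some $Q$ of degree less than $d$ has $Q(\psi_f)=1$, vanishes at $\psi_l$ for all $l\in S'\setminus\{f\}$, and has $\|Q\|_\infty\le\Gamma$.
\end{enumerate}
Note that $\omega=\kappa\Lambda/(N\mu^2)\ge\kappa k'/N$. We use Lemma~\ref{lem:col}(a) throughout this subsection. It shows at once that (a) fails with probability $O(\omega)$.

For (b), the expected number of other elements of $S$ within $1/(2D)$ of $\theta_f$ is at most $\kappa k'/D$. So $|S'|>d$ with probability at most $\omega$. The expected number of pairs in $S$ at distance less than $1/(\alpha MD)$ is at most $2\kappa k'^2/(\alpha MD)$. Each such pair lies in at most four bands. It therefore affects at most $4d$ frequencies whose bands have $|S'|\le d$. Since $MD=Nd$, the expected number of $f$ that violate (b) is $O(\omega k')$.

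For (c), we have $|L(\psi)|\le\min(1,1/(2d\cd{\psi-D\xi}))$ and $\cd{\psi_f-D\xi}\le1/(2\Gamma_2d)$. So every $l$ in the band satisfies
\[
|L(\psi_l)|\le\min\big(1,1/(N\cd{\theta_l-\theta_f})\big).
\]
The square of the right side has mean at most $4\kappa/N$. The terms outside the band contribute at most $\gamma^2\|Y\|^2\le\Lambda/N$. Hence $\E\mathcal N\le5\kappa\Lambda/N$. Averaging over $a_0$ gives $\E\mathcal N'\le2\E\mathcal N$. So (c) fails with probability $O(\omega)$.

For (d), every frequency in the band of the pilot is within $1/N$ of $\theta_f$. Under (a), none of them except $f$ is in $S$. The remaining terms of $\varpi$ have mean square at most $3\kappa\Lambda/N$. So (a) holds and (d) fails with probability $O(\omega)$.

For (e), apply Lemma~\ref{lem:null} in each band, with $h=1600/d$. The bands contain at most $4k'$ elements of $S$ in total. So at most $k'/100$ frequencies satisfy (a) but not (e), whatever $g$ is.

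\subsection{The learned filter cancels the interference}

Assume (a)--(e), and scale so that $|V_f|=1$. In this subsection, the implied constants do not depend on $\alpha$ or $\Gamma$. We use two standard facts. Convolution with $w$ has $\ell_2$ operator norm at most $\|w\|_\infty$. If $\deg w<2d$ and $\|w\|_\infty\le\Gamma_1$, then Bernstein's inequality gives
\begin{equation}\label{eq:bern}
|w(\psi_f)-w(D\xi)|\le4\pi d\,\Gamma_1/(2\Gamma_2d)\le\alpha .
\end{equation}

First we exhibit a competitor. By \eqref{eq:bern}, $|Q(D\xi)-1|\le\alpha$. The polynomial $w^0=QL/Q(D\xi)$ is admissible in step 2, and
\[
\|w^0\|^2\le4\Gamma^2\|L\|^2=4\Gamma^2/d .
\]
The signal $w^0*v'$ is the single tone $f$, with modulus at most $1/(1-\alpha)$. On the $M$ training offsets, $w^0*v''$ has root mean square at most $2\Gamma\sqrt{\mathcal N'}\le\alpha$. Also $\lambda\|w^0\|^2\le2\alpha$, by (d). The minimizer $w$ therefore satisfies
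\[
\mathcal E(w)+\lambda\|w\|^2\le1+O(\alpha)\le2 .
\]
With (d), this gives $\|w\|^2\le16\Gamma^2/(\alpha d)$, and so $\|w\|_\infty\le\sqrt{2d}\,\|w\|\le\Gamma_1$. Applying \eqref{eq:bern} to $w$ and to $L$ gives $|P(\psi_f)-1|=O(\alpha)$.

Next, write $P*v'=L*(w*v)-w*(L*v'')$. Since $\|L\|_\infty=1$,
\[
\frac1M\sum_{0\le j<M-d}|(P*v')(a_0+gDj)|^2\le\big(\sqrt{\mathcal E(w)}+\Gamma_1\sqrt{\mathcal N'}\big)^2\le1+O(\alpha).
\]
The Montgomery--Vaughan inequality \cite{mv} implies the following. If the $\psi_l$ are pairwise at least $\delta'$ apart modulo $1$, then
\[
\sum_{0\le j<M'}\Big|\sum_lc_le(j\psi_l)\Big|^2\ge(M'-1/\delta')\sum_l|c_l|^2 .
\]
Apply it with $M'=M-d$ and $1/\delta'=\alpha M$, as (b) allows. Since $d\le\alpha M$, we get
\[
\sum_{l\in S'}|P(\psi_l)V_l|^2\le1+O(\alpha).
\]
The term $l=f$ alone is at least $1-O(\alpha)$, so the other terms sum to $O(\alpha)$. The frequencies outside $S'$ contribute at most $\Gamma_1^2\mathcal N\le\alpha^2$. Therefore
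\begin{equation}\label{eq:clean}
\sum_{l\ne f}|P(\psi_l)V_l|^2=O(\alpha).
\end{equation}

\subsection{The search}

The filter $P$ does not depend on the $a_i'$ or the $t_i$. By \eqref{eq:clean}, with probability $1-O(\sqrt\alpha)$ the interference has modulus at most $\alpha^{1/4}$ at both offsets of test $i$. The ratio in that test is then within $3\alpha^{1/4}$ of $e(t_i\theta_f)$.

Let $\eta^*$ be the real representative of $\theta_f$ nearest to $\xi$. On the event just described, the test accepts every $\eta$ with $|\eta-\eta^*|\le cr_i$. It accepts $\eta$ only if $\cd{t_i(\eta-\eta^*)}\le2\alpha^{1/4}$. For $r_i\le|\eta-\eta^*|\le3/N$, this has probability at most $18\alpha^{1/4}$, by Lemma~\ref{lem:col}(c).

So Lemma~\ref{lem:search} applies with $p=O(\alpha^{1/4})$. Choose $\alpha$ so that $p\le2^{-18}$. Then $f$ is listed with probability $1-O(\log^{-2}n)$.

Apart from the at most $k'/100$ exceptions to (e), the expected number of missed frequencies is thus $O((\omega+\log^{-2}n)k')$. Markov's inequality gives the first claim.

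\subsection{Sample and computational complexity}

Training uses $O(d^2)$ offsets spaced $gD$ apart, and so $O(DF+Dd^2)=O(NF)$ samples. The pilots use $O(NF)$ samples. Each of the $O(\log n)$ tests uses two runs of $O(d)$ offsets spaced $gD$ apart. These need $O(DF)$ samples, or $O(d)$ if $D=1$.

The filter coefficients come from $O(NF)$ evaluations of $H$ and an FFT, at cost $O(NF^2)$. The $O(d\log n)$ offsets cost $O(DF+\|\chi\|_0)$ each. The pilots, and the values of $H$ needed for subtraction, cost $O(NF+\|\chi\|_0F)$.

In each band, $\mathcal E$ is a Hermitian form with a $2d\times2d$ matrix $\Sigma$. Its first row costs $O(Md)$. Each further entry follows from its diagonal predecessor in $O(1)$ operations. Householder reflections reduce $\Sigma$ to tridiagonal form in $O(d^3)$ operations. Over all bands, this is $O(Nd^2)$.

For each $\xi$, the minimizer is a multiple of $(\Sigma+\lambda I)^{-1}(e(-jD\xi))_j$. With the tridiagonal form it costs $O(d^2)$. Forming $P$ costs $O(d^2)$, the ratios cost $O(d\log n)$, and the search costs $O(\log^2n)$. There are $O(N)$ grid points and $d=O(\log n)$, so the stated bound follows. \hfill$\blacksquare$

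\section{Proof of Theorem~\ref{thm:2}}\label{app:2}

If $\nu k\ge n$, compute the full DFT and keep its $k$ largest entries. If $Y=0$, the algorithm outputs $0$. Assume that neither case holds. Then $N_r=O((4/25)^r\nu k)=O(n)$.

\subsection{Reliability analysis}

Put $\Lambda_0=\|Y_{-k}\|^2+\frac12n^{-C}\|Y\|^2$ and $\Lambda_{r+1}=(1+14\eps_r)\Lambda_r$. For large $C_1$, we have $\Lambda_r\ge N_r\gamma^2\|Y\|^2$. We maintain the following invariant: before round $r$, there is a set $S$ with $|S|\le k_r$ such that $R=Y-\chi$ satisfies $\|R_{\bar S}\|^2\le\Lambda_r$. It holds for $r=0$.

Condition on the earlier rounds. Use Proposition~\ref{prop:loc} with $k'=k_r$ and $\eps'=\eps_r$, so that $\omega\le2^{-r}/C_2$. For large $C_2$, \textsc{Locate} fails with probability at most $2^{-r}/100+O(\log^{-2}n)$.

The argument for conditions (a) and (d) above applies to any fixed frequency. It shows that each single estimate in step 2 is within $\mu/2$ of $R_f$, except with probability $O(\omega)$. Call a listed $f$ \emph{bad} if $|\hat R_f-R_f|>\mu$. This has probability at most $(O(\omega))^{J'/2}$. The list has $O(4^r\nu k_r)$ entries. So a suitable $J'=O(\log2\nu)$ with $J'\ge6$ makes the expected number of bad entries at most $2^{-r}k_r/5000$. There are then more than $k_r/50$ of them with probability at most $2^{-r}/100$.

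Suppose that neither failure occurs. Let $S^+$ consist of the bad entries and the unlisted $f\in S$ with $|R_f|\ge\mu$. Then $|S^+|\le k_r/25=k_{r+1}$. Let $I$ be the set updated in step 3. Outside $S^+$, the new residual has four parts.
\begin{itemize}
\item The entries in $I$ contribute at most $5k_r\mu^2$.
\item The unlisted entries of $S$ contribute at most $k_r\mu^2$.
\item The entries outside $S\cup I$ contribute at most $\Lambda_r-\|R_{I'}\|^2$, where $I'=I\setminus(S\cup S^+)$.
\item The set $U$ of the remaining entries, which are in $S$ and listed but not in $I$, contributes $\|R_U\|^2$.
\end{itemize}
If $U$ is non-empty, then $|I|\ge4k_r$, and so $|I'|\ge2k_r$. For $f\in U$ and $l\in I'$, we have $|\hat R_f|\le|\hat R_l|$, and hence $|R_f|\le|R_l|+2\mu$. Therefore
\[
\|R_U\|^2\le k_r\Big(2\min_{l\in I'}|R_l|^2+8\mu^2\Big)\le\|R_{I'}\|^2+8k_r\mu^2 .
\]
The four parts sum to at most $\Lambda_r+14k_r\mu^2=\Lambda_{r+1}$. This restores the invariant.

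There are $O(\log n)$ rounds, so all of them succeed with probability at least $9/10$. At the end $k_r<1$, so $S$ is empty and
\[
\|Y-\chi\|^2\le e^{28\eps/60}\Lambda_0\le(1+\eps)\Lambda_0 .
\]
Also $\|\chi\|_0\le\sum_r5k_r\le6k$.

\subsection{Sample and computational complexity}

In round $r$, either $D=1$ or $d_r\ge2^{-r}F$. So \textsc{Locate} reads $O(2^rN_r\log n)$ samples. Estimation reads $O(J'N_r\log n)$ more. Both series are geometric, and the total is $O(\nu\log(2\nu)\,k\log n)$. No sampling position depends on the data.

Since $J'=O(\log n)$, round $r$ performs
\[
O\big(N_r\log^2n+k(d_r+J')\log n\big)
\]
operations. We have $\sum_rN_r=O(\nu k)$ and $\sum_rd_r=O(\log n)$. There are $O(\log n)$ rounds, and $J'=O(\nu)$. So the total is $O(\nu k\log^2n)$. \hfill$\blacksquare$

\section{Proof of Proposition~\ref{prop:low}}\label{app:low}

Choose the support uniformly at random, and condition on the sampling pattern, which has $m$ distinct positions. Each $x[t]$ is a sum of $k$ terms of modulus $\|X\|/\sqrt k$ drawn without replacement. Its variance is therefore at most $\|X\|^2$. By the capacity bound for the Gaussian channel, the samples carry at most $m\log_2(1+\mathrm{SNR})$ bits about the support. Fano's inequality shows that at least $\frac12\log_2\binom nk-1$ bits are needed. This is the standard argument; compare \cite{pw}. \hfill$\blacksquare$

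\begin{thebibliography}{99}
\bibitem{rffast} S. Pawar and K. Ramchandran, ``A robust sub-linear time R-FFAST algorithm for computing a sparse DFT,'' arXiv:1501.00320, 2015.
\bibitem{hikp} H. Hassanieh, P. Indyk, D. Katabi and E. Price, ``Nearly optimal sparse Fourier transform,'' \emph{STOC}, 2012.
\bibitem{k17} M. Kapralov, ``Sample efficient estimation and recovery in sparse FFT via isolation on average,'' \emph{FOCS}, 2017.
\bibitem{pw} E. Price and D. Woodruff, ``$(1+\epsilon)$-approximate sparse recovery,'' \emph{FOCS}, 2011.
\bibitem{ffast} S. Pawar and K. Ramchandran, ``Computing a $k$-sparse $n$-length discrete Fourier transform using at most $4k$ samples and $O(k\log k)$ complexity,'' arXiv:1305.0870, 2013.
\bibitem{isit} S. Pawar and K. Ramchandran, ``A robust R-FFAST framework for computing a $k$-sparse $n$-length DFT in $O(k\log n)$ sample complexity using sparse-graph codes,'' \emph{ISIT}, 2014.
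\bibitem{lpr} X. Li, S. Pawar and K. Ramchandran, ``Sub-linear time support recovery for compressed sensing using sparse-graph codes,'' arXiv:1412.7646, 2014.
\bibitem{ghazi} B. Ghazi, H. Hassanieh, P. Indyk, D. Katabi, E. Price and L. Shi, ``Sample-optimal average-case sparse Fourier transform in two dimensions,'' arXiv:1303.1209, 2013.
\bibitem{spright} X. Li, J. Bradley, S. Pawar and K. Ramchandran, ``SPRIGHT: A fast and robust framework for sparse Walsh--Hadamard transform,'' arXiv:1508.06336, 2015.
\bibitem{ikp} P. Indyk, M. Kapralov and E. Price, ``(Nearly) sample-optimal sparse Fourier transform,'' \emph{SODA}, 2014.
\bibitem{ik} P. Indyk and M. Kapralov, ``Sample-optimal Fourier sampling in any constant dimension,'' \emph{FOCS}, 2014.
\bibitem{ccsw} D. Cai, X. Chen, X. Shao and Y. Wang, ``Improved algorithms for learning Fourier-sparse signals,'' arXiv:2608.06385, 2026.
\bibitem{cl} M. Cheraghchi and J. Lyu, ``A nonadaptive sparse Fourier transform in every dimension,'' arXiv:2611.25334, 2026.
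\bibitem{gms} A. Gilbert, S. Muthukrishnan and M. Strauss, ``Improved time bounds for near-optimal sparse Fourier representations,'' \emph{SPIE Wavelets XI}, 2005.
\bibitem{km} E. Kushilevitz and Y. Mansour, ``Learning decision trees using the Fourier spectrum,'' \emph{SIAM J. Comput.}, vol.~22, 1993.
\bibitem{glps} A. Gilbert, Y. Li, E. Porat and M. Strauss, ``Approximate sparse recovery: Optimizing time and measurements,'' \emph{STOC}, 2010.
\bibitem{pst} E. Price, J. Scarlett and N. Tan, ``Fast splitting algorithms for sparsity-constrained and noisy group testing,'' \emph{Information and Inference}, vol.~12, 2023.
\bibitem{capon} J. Capon, ``High-resolution frequency-wavenumber spectrum analysis,'' \emph{Proc. IEEE}, vol.~57, 1969.
\bibitem{mv} H. Montgomery and R. Vaughan, ``Hilbert's inequality,'' \emph{J. London Math. Soc.} (2), vol.~8, pp.~73--82, 1974.
\bibitem{alman} J. Alman, ``Faster Walsh--Hadamard transform and matrix multiplication over finite fields using lookup tables,'' arXiv:2211.04643, 2022.
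\end{thebibliography}
\end{document}
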